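\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defi*}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Om}{\mathcal{O}^-}
\newcommand{\sm}{\smallsetminus}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}}

\title{Periodic points on the boundaries of Baker domains and basins\\ of transcendental maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

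\begin{document}
\maketitle

\begin{abstract}
We prove that the boundary of an invariant Fatou component of a transcendental entire or meromorphic function contains infinitely many accessible repelling periodic points whenever the function is not injective on the component. In particular, this holds for every non-univalent Baker domain. For attracting basins, parabolic basins and doubly parabolic Baker domains these points are dense in the boundary, which extends a theorem of Przytycki and Zdunik from rational to transcendental maps. Nothing is assumed about the singular values or the connectivity of the component. We also show that every non-univalent Baker domain of an entire function has a set of accessible boundary points of positive Hausdorff dimension outside its Carath\'eodory set.
\end{abstract}

\section{Introduction}

Let $f$ be a transcendental entire or meromorphic function, with Fatou set $\mathcal F(f)$ and Julia set $\J(f)$; see \cite{Ber93} for background. Repelling periodic points are dense in $\J(f)$. However, the boundary of a single Fatou component may be a small part of $\J(f)$, approached by periodic points only from outside. This paper is about whether such a boundary contains periodic points, and where they accumulate.

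We work in the class $\mathbb K$ of functions which are meromorphic in $\Omega(f)=\Ch\sm E(f)$, where $E(f)$ is a non-empty compact countable set of essential singularities \cite{Bol97,BDH01}. We normalize so that $\infty\in E(f)$. This class is closed under composition, so results on invariant Fatou components apply to periodic ones as well. An invariant component $U$ is a rotation domain, an attracting basin, a parabolic basin or a Baker domain. If $U$ is simply connected and $\varphi\colon\D\to U$ is a Riemann map, then $g=\varphi^{-1}\circ f\circ\varphi$ is the {\em associated inner function}. Cowen's classification \cite{Cow81}, applied to $g$, divides Baker domains into {\em hyperbolic}, {\em simply parabolic} and {\em doubly parabolic} ones.

For rational maps, Przytycki and Zdunik \cite{PZ94} showed that accessible repelling periodic points are dense in the boundary of each attracting or parabolic basin. The transcendental results known so far need control of the singular values, or of the postsingular set $P(f)$. Density was proved for the Baker domains of $z+e^{-z}$ in \cite{FJ23}, and for a class of entire functions in \cite{JF23}. Jov\'e \cite{Jov24a} proved it for simply connected basins, and for simply connected doubly parabolic Baker domains with recurrent boundary map, provided that $P(f)$ misses both a disk centred on $\partial U$ and a crosscut neighbourhood in $U$. In \cite{Jov24b} the first of these two conditions is replaced by hypotheses on the singular values and the Lyapunov exponent. Bounds on the periods for expanding Baker domains appear in \cite{JP26}.

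Our starting point is Jov\'e's paper \cite{Jov24c} on hyperbolic and simply parabolic Baker domains. Its Theorem D gives periodic boundary points for non-univalent simply connected domains of these types, if $P(f)$ misses $\overline{\varphi(N)}$ for a crosscut neighbourhood $N$ of some point of the Julia set $\J(g)$. Without such hypotheses, the existence of even one periodic boundary point is recorded as open in \cite{Jov24a,Jov24c}.

We remove all hypotheses on the singular values. To say where the periodic points lie, write $U^*$ for $U$ with its attracting fixed point removed, if it has one.

\begin{defi*}{\bf (Limit set)}
Let $U$ be an invariant Fatou component which is not a rotation domain. Its {\em limit set} $\Lambda(U)$ consists of the points $x\in\widehat\partial U$ for which there are $y_k\in U$ and $n_k\ge0$ such that $y_k\to x$ and the points $f^{n_k}(y_k)$ stay in a compact subset of $U^*$.
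\end{defi*}

We call $x\in\partial U$ {\em periodically accessible} if, for some $n\geq1$, there is a curve $\Gamma\colon[0,\infty)\to U$ landing at $x$ with $f^n(\Gamma(t+1))=\Gamma(t)$ for all $t$. An {\em accessible repeller} is a Cantor set $\mathcal C\subset\partial U$ of positive Hausdorff dimension with the following properties: some iterate of $f$ maps $\mathcal C$ onto itself, is expanding there, and is conjugate there to the one-sided shift on two symbols; every point of $\mathcal C$ is accessible from $U$; and every periodic point of $\mathcal C$ is periodically accessible.

\begin{thmA}{\bf (Periodic boundary points)}
Let $f\in\mathbb K$, and let $U$ be an invariant Fatou component on which $f$ is not injective. Then $\Lambda(U)\neq\emptyset$, and the following holds.
\begin{enumerate}[label={\em(\alph*)}]
\item Every neighbourhood of a point of $\Lambda(U)$ contains an accessible repeller. In particular, $\partial U$ contains infinitely many accessible repelling periodic points.
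\item $\Lambda(U)$ is the closure in $\Ch$ of the set of periodically accessible repelling periodic points.
\item There is an accessible point $x\in\partial U$ whose orbit has $\Lambda(U)$ as its set of limit points. If $f|_U$ has infinite degree, then $\Lambda(U)$ meets $E(f)$. In that case $x$ is bungee: its orbit accumulates both in $\Omega(f)$ and on $E(f)$.
\end{enumerate}
\end{thmA}

Non-injectivity cannot be dropped, since some univalent Baker domains have only escaping boundary points \cite[Thm.~4]{BW91}.

The second result is the transcendental Przytycki--Zdunik theorem. Here $U$ may be multiply connected; Definition \ref{def-dp} says what doubly parabolic means in that case.

\begin{thmB}{\bf (Density of periodic boundary points)}
Let $f\in\mathbb K$, and let $U$ be an invariant attracting basin, parabolic basin or doubly parabolic Baker domain. Then $\Lambda(U)=\widehat\partial U$. Accessible repelling periodic points are dense in $\partial U$, and some accessible point has a dense orbit in $\partial U$.
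\end{thmB}

We do not assume that the boundary map is recurrent. The list of components is sharp in the sense that each of the other two types of Baker domain has non-univalent examples in which periodic points are not dense; see \cite{BZ12} and \cite[Prop.~C]{Jov24c}.

Finally, let $U$ be a simply connected Baker domain and let $p\in\partial\D$ be the Denjoy--Wolff point of $g$. Following \cite{Jov24c}, the {\em Carath\'eodory set} consists of the points of $\partial U$ whose orbit eventually stays in $\overline{\varphi(N)}$, for each crosscut neighbourhood $N$ of $p$.

\begin{thmC}{\bf (Non-univalent Baker domains)}
Let $f\in\mathbb K$, and let $U$ be a non-univalent simply connected Baker domain, of any type.
\begin{enumerate}[label={\em(\alph*)}]
\item For every crosscut neighbourhood $N$ of a point of $\J(g)$, there is an accessible repeller $\mathcal C$ all of whose points are landing points of curves in $\varphi(N)$.
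\item Given crosscut neighbourhoods $N_1,N_2,\dots$ of points of $\J(g)$, the point $x$ in Theorem A(c) can be chosen so that $f^{n_k}(x)\in\overline{\varphi(N_k)}$ for some $n_1<n_2<\cdots$.
\item If $f$ is entire, the repeller in (a) can be chosen disjoint from the Carath\'eodory set.
\end{enumerate}
\end{thmC}

Thus Theorems B, D(a) and D(b) of \cite{Jov24c} hold with no condition on $P(f)$. We do not recover Theorem D(c) of that paper in full. It asserts density for hyperbolic and simply parabolic domains when $\J(g)=\partial\D$, under further conditions on $P(f)$. Theorem A gives density whenever $\Lambda(U)=\widehat\partial U$. This equality holds if $U$ is completely invariant, by Montel's theorem, and also if $\J(g)=\partial\D$ and $\widehat\partial U$ is locally connected, by Theorem C(a). We have not decided whether $\J(g)=\partial\D$ alone implies it.

The proof of Theorem A uses the geometric coding trees of Przytycki \cite{Prz86}, as does \cite{PZ94}; see \cite{BK07} for the transcendental case. We control their edges by a length--area argument, in the spirit of \cite{Fug57,PS91}. The new step is to measure length in a complete metric of finite area, in which the singularities and critical points are infinitely far away, and then to discard all words containing a subword that codes a long edge. A counting criterion of Miller \cite{Mil12} shows that a subshift survives. Its branches land on a compact expanding set, and near that set inverse branches exist regardless of the singular values. For Theorem B we count the sheets of $f^n$ over a piece of $U$ that the backward orbits miss, and contradict the recurrence of planar Brownian motion.

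\medskip\noindent{\bf Notation.}
We write $\partial U$ for the boundary of $U$ in $\Omega(f)$, and $\widehat\partial U$ for its boundary in $\Ch$. The Euclidean disk of centre $x$ and radius $r$ is $D(x,r)$, and $dA$ is Euclidean area. The set of points at which some iterate of $f$ is undefined is $E_\infty$; it is a countable subset of $\J(f)$. A crosscut neighbourhood of $\zeta\in\partial\D$ is understood to contain $\D\cap D(\zeta,r)$ for some $r>0$. We use freely the classification of invariant components, the complete invariance of $\mathcal F(f)$, and the fact that $\J(f)$ is perfect \cite{Bol97,BDH01}.

\section{Lifting paths in a Fatou component}

From now on $U\subset\C$ is an invariant Fatou component of $f\in\mathbb K$ which is not a rotation domain. The iterates converge locally uniformly in $U$ to a point outside $U^*$. Hence, for $z\in U^*$, the backward orbit
\[\Om(z)\coloneqq U\cap\bigcup_{n\ge0}f^{-n}(z)\]
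has no accumulation point in $U$, and each $y\in\Om(z)$ satisfies $f^{m}(y)=z$ for exactly one $m=m(y)$.

\subsection{A complete metric of finite area}

Let $X\coloneqq\{z\in\Omega(f): f(z)\ne\infty,\ f'(z)\neq0\}$. Its complement $\Ch\sm X=\{a_1,a_2,\dots\}$ is compact and countable. Let $d_j(z)$ be the spherical distance from $z$ to $a_j$, and put
\[\rho(z)\coloneqq\frac{2}{1+|z|^2}\Big(1+\sum_j\frac{2^{-j}}{d_j(z)\log(10/d_j(z))}\Big),\qquad z\in X.\]
The function $\rho$ is continuous, and $\int_X\rho^2\,dA<\infty$ by Minkowski's inequality. We write $\ell$ for length in the metric $\rho|dz|$, which dominates the spherical metric. Since $\int_0 dt/(t\log(10/t))$ diverges,
\begin{equation}\label{eq-complete}
\text{every curve in $X$ with $\ell<\infty$ lands at a point of $X$.}
\end{equation}

\subsection{Regular paths}

Paths in this subsection are piecewise $C^1$ and defined on compact intervals. A {\em lift of order $n\ge 0$} of a path $\gamma$ in $U$ is a path $\tilde\gamma$ in $U$ with $f^n\circ\tilde\gamma=\gamma$. Let $\mathrm{Cr}$ be the countable set formed by the critical points of $f$ in $U$ and their forward orbits. If $\gamma$ avoids $\mathrm{Cr}$, then its lifts lie in $X$, and two lifts of the same order which agree at one parameter coincide.

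\begin{defi}{\bf (Regular path)}
A path $\gamma$ in $U^*\sm\mathrm{Cr}$ is {\em regular} if, for all $n$ and $t$, each point of $U\cap f^{-n}(\gamma(t))$ equals $\tilde\gamma(t)$ for a lift $\tilde\gamma$ of order $n$, and
\[\sum_{n\ge0}\ \sum_{\tilde\gamma\text{ of order }n}\ell(\tilde\gamma)^2<\infty.\]
\end{defi}

Subpaths, reversals, concatenations and lifts of regular paths are regular.

\begin{lemma}{\bf (Almost every path is regular)}\label{lem-regular}
\begin{enumerate}[label={\em(\alph*)}]
\item Let $(s,t)\mapsto\gamma_s(t)$ be a local diffeomorphism from an open subset of $\mathbb R^2$ into $U^*$. For almost every $s$, all compact arcs of $\gamma_s$ are regular.
\item There is a set $Z\subset U^*$ of full area, with $U\cap f^{-1}(Z)\subset Z$, such that any two points of $Z$ in a domain $V\subset U^*$ are joined by a regular path in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
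For $w\in U^*\sm\mathrm{Cr}$, let
\[H(w)\coloneqq\sum_{n\ge0}\ \sum_{y\in U,\ f^n(y)=w}\frac{\rho(y)^2}{|(f^n)'(y)|^2}.\]
If $L\subset U^*$ is compact, there is $n_L$ with $f^n(L)\cap L=\emptyset$ for $n\ge n_L$. So every orbit visits $L$ at most $n_L$ times, and a change of variables gives
\[\int_LH\,dA=\sum_{n\ge 0}\int_{U\cap f^{-n}(L)}\rho^2\,dA\le n_L\int_X\rho^2\,dA<\infty.\]

We claim that a path $\gamma$ in $U^*\sm\mathrm{Cr}$ with $\int_\gamma H\,|dw|<\infty$ is regular. A lift of order $n$ defined on a half-open subinterval has finite length, at most $\int_\gamma H^{1/2}|dw|$. The same holds for its images under $f,\dots,f^{n}$. By \eqref{eq-complete}, it lands at a point $a$ near which $f^n$ is holomorphic and injective. As $f^n(a)\in U$, the point $a$ is in the Fatou set, hence in $U$, and the lift continues. So all the required lifts exist. By the Cauchy--Schwarz inequality, $\sum\ell(\tilde\gamma)^2\le\int_\gamma|dw|\cdot\int_\gamma H\,|dw|$. This proves the claim, and (a) follows from Fubini's theorem.

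Let $Z_0$ be the set of $q\in U^*\sm\mathrm{Cr}$ such that $H(w)/|w-q|$ is integrable near $q$. It has full area. Integration in polar coordinates shows that, for $q\in Z_0$ and almost every direction, the segments in $U^*$ issuing from $q$ in that direction are regular. Hence two points of $Z_0$ in a disk contained in $V$ are joined in that disk by two regular segments. A chain of disks then joins any two points of $Z_0\cap V$. Now take $Z\coloneqq U^*\sm\bigcup_{n\ge0}f^n(U\sm Z_0)$.
\end{proof}

In particular, almost every small circle about a point of $U^*$ is regular and meets $Z$.

\subsection{The limit set}

\begin{lemma}{\bf (Curves to the boundary)}\label{lem-access}
Let $Y\subset\Ch$ be a domain which meets $\J(f)$, and let $y\in Y\cap U$. There is a curve in $Y\cap U$ from $y$ to a point of $Y\cap\partial U\sm E_\infty$. Its image under any iterate lands at a point of $\J(f)$.
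\end{lemma}

\begin{proof}
The set $Y\cap\J(f)$ is uncountable, and $Y\sm E_\infty$ is path connected. Join $y$ to a point of $\J(f)$ within $Y\sm E_\infty$, and stop on first leaving $U$.
\end{proof}

\begin{lemma}{\bf (Backward orbits and the limit set)}\label{lem-limit}
Let $z\in Z$. Suppose that $y_k\in U$ leaves every compact subset of $U$, while $f^{n_k}(y_k)$ stays in a compact subset of $U^*$. Then, along a subsequence, $y_k$ is joined to $\Om(z)$ by paths in $U$ whose spherical diameters tend to $0$. Consequently, $\Lambda(U)$ is the set of accumulation points of $\Om(z)$, and it is closed.
\end{lemma}

\begin{proof}
We may assume that $f^{n_k}(y_k)\to w\in U^*$. Let $\beta$ be a regular path which runs around a small circle centred at $w$ and then goes to $z$. Lemma \ref{lem-access} gives curves $c_k$ from $y_k$ to $\partial U\sm E_\infty$ whose diameters tend to $0$. For large $k$, the curve $f^{n_k}(c_k)$ crosses the circle, so $c_k$ meets a lift $\beta_k$ of $\beta$ of order $n_k$. This lift ends in $\Om(z)$. Each lift of $\beta$ is a compact subset of $U$, so it meets only finitely many $c_k$. Regularity now gives $\ell(\beta_k)\to0$.
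\end{proof}

\begin{lemma}{\bf (Degree)}\label{lem-degree}
All points of $Z$ have the same number $d\in\{1,2,\dots,\infty\}$ of preimages in $U$, and no point of $U$ has more. If $d=1$, then $\Lambda(U)$ is a single point.
\end{lemma}

\begin{proof}
The first statement follows by lifting regular paths, since $f$ is open and $Z$ is dense. If $d=1$, then $\Om(z)=\{y_0,y_1,\dots\}$ with $y_0=z$ and $f(y_{n+1})=y_n$. The lift of order $n$ of a regular path from $y_0$ to $y_1$ joins $y_n$ to $y_{n+1}$. So the spherical distance between $y_n$ and $y_{n+1}$ tends to $0$. Thus $\Lambda(U)$ is a continuum contained in the countable set of singularities and fixed points of $f$.
\end{proof}

\section{A horseshoe on the boundary}

\begin{defi}{\bf (Admissible branches and horseshoes)}
Let $B\subset\C$ be a disk which meets $\J(f)$, and let $V$ be a component of $B\cap U$. A holomorphic branch $F$ of $f^{-n}$ on $B$, with $n\ge1$, is {\em admissible} if $F(B)$ is relatively compact in $B$ and $F(V)\subset V$. A {\em horseshoe} consists of $B$, $V$ and two distinct admissible branches $F_0,F_1$ of the same $f^{-n}$.
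\end{defi}

If $F(B)\subset B$, then $F(V)$ is a connected subset of $B\cap\mathcal F(f)$. So, to check that $F(V)\subset V$, it is enough to find one point of $V$ which is mapped into $V$. Compositions of admissible branches are admissible, and distinct branches of the same $f^{-n}$ have disjoint images.

\begin{lemma}{\bf (Limits of admissible branches)}\label{lem-nested}
Let $R_1,R_2,\dots$ be admissible branches whose images lie in one compact subset of $B$. Then $\bigcap_kR_1\circ\dots\circ R_k(B)$ is a single point of $\partial U$, at which a curve in $V$ lands. If all $R_k$ are equal, it is a periodically accessible repelling periodic point.
\end{lemma}

\begin{proof}
The $R_k$ contract the hyperbolic metric of $B$ uniformly, so the nested sets shrink to a point. Each of them meets $\J(f)$, so this point is in $\J(f)$. Fix $z\in V$ and paths $\beta_k$ in $V$ from $z$ to $R_k(z)$. The concatenation of the paths $R_1\circ\dots\circ R_{k-1}\circ\beta_k$ lies in $V$ and lands at the point. If all $R_k$ are equal, take all $\beta_k$ equal.
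\end{proof}

It follows that the limit set of the iterated function system $\{F_0,F_1\}$ of a horseshoe is an accessible repeller. That such a limit set has positive dimension is standard \cite[Prop.~9.7]{Fal90}; this fact is used in the same way in \cite{Sta94,Jov24c}.

\begin{prop}{\bf (Existence of a horseshoe)}\label{prop-horseshoe}
If $f|_U$ is not injective, then there is a horseshoe.
\end{prop}

\begin{proof}
The proof has four steps.

\step{1}{A coding tree.}
By Lemma \ref{lem-degree}, a point $z\in Z$ has two distinct preimages $z_0,z_1\in Z$. Choose regular paths $\gamma_0,\gamma_1$ from $z$ to $z_0,z_1$, and put $z_\emptyset=z$. For a finite word $w$ in the letters $0,1$ and a letter $a$, define inductively the edge $e_{wa}$ as the lift of $\gamma_a$ of order $|w|$ starting at $z_w$, and let $z_{wa}$ be its endpoint. By induction and uniqueness of lifts,
\begin{equation}\label{eq-tree}
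f(z_{aw})=z_w,\qquad f\circ e_{aw}=e_w\quad(\text{the latter for }w\ne\emptyset).
\end{equation}

Distinct words of the same length give distinct vertices. Indeed, suppose that $z_{wa}=z_{w'a'}$ with $|w|=|w'|$. Applying $f^{|w|}$ gives $a=a'$. The two edges are then lifts of $\gamma_a$ with the same endpoint, so $z_w=z_{w'}$, and we conclude by induction. Hence distinct words give distinct lifts, and
\[M\coloneqq\sum_w\ell(e_w)^2<\infty.\]

\step{2}{A subshift with short edges.}
Put $\theta=9/10$, so that $\theta^{-2}<3/2$. At most $M\theta^{-2n}$ words of length $n$ satisfy $\ell(e_w)>\theta^n$. For a large integer $n_*$, let
\[\mathcal B\coloneqq\{w:|w|\ge n_*,\ \ell(e_w)>\theta^{|w|}\}\cup\{v^{n_*}:v\ne\emptyset\},\]
where $v^{n_*}$ is the word $v$ repeated $n_*$ times. We choose $n_*$ so that
\[\sum_{w\in\mathcal B}\Big(\frac23\Big)^{|w|-1}\le\frac32\sum_{n\ge n_*}M\Big(\frac{2}{3\theta^2}\Big)^n+\frac32\sum_{j\ge1}2^j\Big(\frac23\Big)^{n_*j}\le\frac12.\]
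This is Miller's condition \cite{Mil12}, and we apply it by counting, as in \cite{Ros22}. Let $c_n$ be the number of words of length $n$ with no subword in $\mathcal B$. If adding a letter to such a word creates a subword in $\mathcal B$, that subword is a suffix. Assuming $c_{k+1}\ge\frac32c_k$ for all $k<n$, we get
\[c_{n+1}\ge2c_n-\sum_{w\in\mathcal B,\ |w|\le n+1}c_{n+1-|w|}\ge2c_n-c_n\sum_{w\in\mathcal B}\Big(\frac23\Big)^{|w|-1}\ge\frac32c_n.\]
So $c_n>0$ for all $n$. Therefore the set $\Sigma\subset\{0,1\}^{\mathbb N}$ of sequences with no subword in $\mathcal B$ is non-empty. It is compact and invariant under the shift $\sigma$.

\step{3}{A compact expanding set.}
For $\omega\in\Sigma$, write $\omega|n$ for its prefix of length $n$. Let $b_m(\omega)$ be the curve formed by the edges $e_{\omega|n}$ with $n>m$; it starts at $z_{\omega|m}$. For $m\ge n_*$ we have $\ell(b_m(\omega))\le10\,\theta^m$. By \eqref{eq-complete}, this curve lands at a point $x(\omega)\in X$, which depends continuously on $\omega$. Thus $K\coloneqq x(\Sigma)$ is a compact subset of $X$, and $f(x(\omega))=x(\sigma\omega)$ by \eqref{eq-tree}. Points of $K$ are accumulation points of $\Om(z)$, so $K\subset\partial U$. Since $K$ is bounded, there is $C$ such that
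\begin{equation}\label{eq-tail}
b_m(\omega)\subset D(x(\omega),C\theta^m)\qquad\text{for all $\omega\in\Sigma$ and all large $m$.}
\end{equation}

We claim that for each $x=x(\omega)\in K$ there is $k$ with $|(f^k)'(x)|>2$. Since $f'\ne0$ on $K$, there is $C'$ such that
\[|f(y)-f(x')|\le|f'(x')|\,|y-x'|\,(1+C'|y-x'|)\]
for all $x'\in K$ and all $y$ in a disk of fixed radius about $x'$. Suppose that the claim fails at $x$, and let $y=z_{\omega|n}$ with $n$ large. By \eqref{eq-tail} and induction on $k\le n$,
\[|f^k(y)-f^k(x)|\le|(f^k)'(x)|\,C\theta^n\,(1+4CC'\theta^n)^k\le4C\theta^n.\]
But $f^n(y)=z$ is at a positive distance from $K$. This is a contradiction for large $n$.

By compactness, the integer $k$ in the claim can be taken bounded on $K$. As $|f'|$ is bounded below on $K$, there is $q$ with $|(f^q)'|\ge4$ on $K$. Choose $r>0$ so that, for each $x\in K$, the branch of $f^{-q}$ sending $f^q(x)$ to $x$ is defined on $D(f^q(x),4r)$ and has derivative at most $1/2$ in modulus. Composing such branches, we obtain the following. If $n\ge3q$ is a multiple of $q$ and $x\in K$, then the branch of $f^{-n}$ sending $f^n(x)$ to $x$ is defined on $D(f^n(x),4r)$ and maps it into $D(x,r/2)$.

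\step{4}{Closing the orbits.}
Fix a large $m$ with $C\theta^m<r/2$, and fix $\omega\in\Sigma$. There are multiples $t_1<t_2<\cdots$ of $q$, with gaps at least $3q$, such that all the sequences $\omega^i\coloneqq\sigma^{t_i}\omega$ begin with the same word $u$ of length $m$. Write $\omega^i=v_i\,\omega^{i+1}$, where $|v_i|=t_{i+1}-t_i$, and put $x_i=x(\omega^i)$. Let $B\coloneqq D(z_u,2r)$, and let $V$ be the component of $B\cap U$ containing $z_u$. By \eqref{eq-tail}, $|x_i-z_u|<r/2$ and $b_m(\omega^i)\subset V$ for all $i$.

Let $R_i$ be the branch of $f^{-|v_i|}$ sending $x_{i+1}$ to $x_i$. It is defined on $B$, and $R_i(B)\subset D(z_u,r)$. Both $R_i(b_m(\omega^{i+1}))$ and $b_{m+|v_i|}(\omega^i)$ are mapped by $f^{|v_i|}$ to $b_m(\omega^{i+1})$. Both land at $x_i$, where $f^{|v_i|}$ is locally injective, so they coincide. Hence $R_i(z_u)=z_{v_iu}\in V$, and $R_i$ is admissible.

The path in the tree from $z_u$ to $z_{v_ju}$ is part of $b_m(\omega^j)$, so it lies in $B$. By \eqref{eq-tree} and uniqueness of lifts, $R_i$ maps it to the path in the tree from $z_{v_iu}$ to $z_{v_iv_ju}$. Thus
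\[R_i\circ R_j(z_u)=z_{v_iv_ju}.\]
Suppose that $R_1$ commutes with every $R_i$. Then $v_1v_i=v_iv_1$ for all $i$, by step (1). So $v_1$ commutes with each word $v_1v_2\cdots v_k$, which is therefore a prefix of $v_1v_1v_1\cdots$. Then $\omega$ contains $v_1^{n_*}\in\mathcal B$, a contradiction. Hence, for some $i$, the branches $F_0=R_1\circ R_i$ and $F_1=R_i\circ R_1$ are distinct, and they form a horseshoe.
\end{proof}

\section{Distribution of periodic points. Proof of Theorems A and C}

In this section $f|_U$ is not injective. We fix a horseshoe $(B,V,F_0,F_1)$, whose branches invert $f^n$, and a point $z\in V\cap Z$.

\subsection{Moving the horseshoe along a backward orbit}

\begin{prop}{\bf (Branches passing near a given preimage)}\label{prop-spread}
Let $\varepsilon>0$. For all but finitely many $y\in\Om(z)$, there are an admissible branch $F$ of some $f^{-k}$ and an integer $0\le j<k$ such that $G\coloneqq f^j\circ F$ has the following properties. The set $G(B)$ lies in the spherical $\varepsilon$-neighbourhood of $y$, and $G(z)$ is joined to $y$ by a path in $U$ within this neighbourhood.
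\end{prop}

\begin{proof}
Choose regular paths $\beta_a$ in $V$ from $z$ to $F_a(z)$, for $a=0,1$. For a word $w=a_1\cdots a_l$, let $F_w=F_{a_1}\circ\dots\circ F_{a_l}$. The paths $F_w\circ\beta_a$ are the edges of a binary tree rooted at $z$. For $\omega\in\{0,1\}^{\mathbb N}$, let $c(\omega)$ be the corresponding infinite branch. It lands at the point $\bigcap_lF_{\omega|l}(B)$.

For $y\in\Om(z)$, lift this tree under $f^{m(y)}$, starting at $y$. Let $c_y(\omega)$ be the lift of $c(\omega)$, and let $e(y)$ be the sum of $\ell^2$ over all the lifted edges. The edge $F_w\circ\beta_a$ gives a lift of $\beta_a$ of order $m(y)+n|w|$. For a fixed value $m$ of $m(y)$, distinct triples $(y,w,a)$ give distinct lifts. So $\sum_{m(y)=m}e(y)$ is at most the sum of $\ell^2$ over the lifts of $\beta_0,\beta_1$ of order at least $m$. This is finite, and tends to $0$ as $m\to\infty$. Therefore $e(y)$ exceeds any given positive number for only finitely many $y$.

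Choose $\omega$ at random by tossing a fair coin. The edge $F_w\circ\beta_a$ is used with probability $2^{-|w|-1}$, and the squares of these probabilities add up to $1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-mean}
\mathbb E\,\ell(c_y(\omega))\le e(y)^{1/2}.
\end{equation}

Now let $y$ satisfy $e(y)^{1/2}<\varepsilon/8$, and let $\beta$ be a regular path from $z$ to $y$. For $i\geq 1$, let $\tilde\beta$ be the lift of $\beta$ of order $j=in$ starting at $F_0^i(z)\in V\cap F_0(B)$, and let $y'$ be its endpoint. Then $f^j(y')=y$. Let $\delta>0$ be the spherical distance from $F_0(B)$ to $\partial B$. Taking $i$ large, we have
\[\ell(\tilde\beta)+4e(y')^{1/2}<\delta.\]
By \eqref{eq-mean} and Markov's inequality, there is $\omega$ such that
\[\ell(c_y(\omega))<\varepsilon/2,\qquad\ell(c_{y'}(\omega))\le4e(y')^{1/2},\qquad\ell(c_{y''}(\omega))<\infty\ \text{ for all }y''\in\Om(z).\]
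In particular, $c_{y'}(\omega)$ lies in $V$ and lands at a point $a\in B$.

Let $m=m(y')$. The images of $c_{y'}(\omega)$ under $f,\dots,f^m$ have finite length, so they land in $X$. Hence $f^m$ is holomorphic and injective near $a$, and $f^m(a)$ is the landing point of $c(\omega)$. Let $R$ be the local inverse of $f^m$ with $R(f^m(a))=a$. If $w$ is a long prefix of $\omega$, then $F\coloneqq R\circ F_w$ is defined on $B$. The sets $F(B)$ and $f^j(F(B))$ then lie in neighbourhoods of $a$ and $f^j(a)$ which are as small as we please.

The part of $c(\omega)$ after $F_w(z)$ lies in $F_w(B)$, and $R$ maps it to the corresponding part of $c_{y'}(\omega)$. So $F(z)$ lies on $c_{y'}(\omega)\subset V$, and $F$ is admissible. Finally, $G(z)=f^j(F(z))$ lies on $c_y(\omega)$. This curve starts at $y$, lands at $f^j(a)$, and has length less than $\varepsilon/2$.
\end{proof}

\subsection{Proof of Theorem A}

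The set $\Om(z)$ is infinite, so $\Lambda(U)\neq\emptyset$ by Lemma \ref{lem-limit}.

\medskip\noindent(a) Let $x\in\Lambda(U)$. Every neighbourhood of $x$ contains infinitely many points of $\Om(z)$. So Proposition \ref{prop-spread} gives $F$ and $G=f^j\circ F$ with $G(B)$ in a prescribed neighbourhood of $x$. The branches $F\circ F_0$ and $F\circ F_1$ form a horseshoe, whose limit set $\mathcal C_0\subset F(B)$ is an accessible repeller. The map $f^j$ is univalent on $F(B)$, commutes with $f$ and preserves $U$. Hence
\begin{equation}\label{eq-repeller}
\mathcal C\coloneqq f^j(\mathcal C_0)=G\big(F_0(\mathcal C_0)\cup F_1(\mathcal C_0)\big)\subset G(B)
\end{equation}
is an accessible repeller. Note that its points are landing points of curves in $G(V)$.

\medskip\noindent(b) One inclusion follows from (a). Conversely, let $\Gamma$ be a curve as in the definition of a periodically accessible point, and pick $t$ with $\Gamma(t)\in U^*$. The points $y_k=\Gamma(t+k)$ show that its landing point is in $\Lambda(U)$, which is closed.

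\medskip\noindent(c) Take a sequence $(\xi_k)$ in $\Lambda(U)$ every tail of which is dense in $\Lambda(U)$. Choose branches $F^{(k)}$ and $G_k=f^{j_k}\circ F^{(k)}$ as in (a), with $G_k(B)$ within spherical distance $1/k$ of $\xi_k$. Let $x_k$ be the point given by Lemma \ref{lem-nested} for the sequence $(F_0\circ F^{(l)})_{l\ge k}$, and let $x=x_1$. Then $x_k=F_0\circ F^{(k)}(x_{k+1})$, so the orbit of $x$ passes successively through the points
\begin{equation}\label{eq-visits}
f^{n+j_k}(x_k)=G_k(x_{k+1}),\qquad k=1,2,\dots
\end{equation}
Therefore it accumulates at every point of $\Lambda(U)$. Each point of this orbit is a limit of points of $\Om(z)$, so the orbit lies in $\Lambda(U)$ and has no other limit points.

If $f|_U$ has infinite degree, then $z$ has infinitely many preimages in $U$, by Lemma \ref{lem-degree}. They can accumulate only on $E(f)$, so $\Lambda(U)$ meets $E(f)$. \hfill$\square$

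\subsection{Proof of Theorem C}

Recall that $\J(g)\subset\partial\D$ is the complement of the set where the iterates of $g$, extended by reflection, are defined and normal. We use the following results.

\begin{thm}{\bf (Julia set of the inner function, {\normalfont\cite[Lemmas 8 and 13]{BD99}, \cite[Thm.~2.34]{Bar08}})}\label{thm-inner}
Let $U$ be a non-univalent simply connected Baker domain. Then $\J(g)$ is a non-empty perfect set. If $g$ is not rational, $\J(g)$ is the closure of the set of singularities of the inner functions $g^k$, $k\ge1$. If $f$ is entire, $\J(g)$ lies in the closure of the set $\Theta$ of points at which $\varphi$ has radial limit $\infty$.
\end{thm}

\begin{lemma}{\bf (Koebe's lemma, {\normalfont\cite[Cor.~9.1]{Pom75}})}\label{lem-koebe}
For every $\delta>0$ there is $\varepsilon>0$ such that each path in $U$ of spherical diameter less than $\varepsilon$ has a preimage under $\varphi$ of diameter less than $\delta$.
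\end{lemma}

\noindent(a) Let $N$ be a crosscut neighbourhood of $\zeta\in\J(g)$, and fix a closed disk $L\subset\D$. Every neighbourhood of $\zeta$ contains a point which some iterate of $g$ maps into $L$. For rational $g$, this is Montel's theorem. Otherwise it follows from Theorem \ref{thm-inner}, because the cluster set of an inner function at a singularity is $\overline\D$.

By Lemmas \ref{lem-limit} and \ref{lem-koebe}, the set $\varphi^{-1}(\Om(z))$ accumulates at $\zeta$. Apply Proposition \ref{prop-spread} with $\varepsilon$ small and $\varphi^{-1}(y)$ close to $\zeta$. Lemma \ref{lem-koebe} gives $G(V)\subset\varphi(N)$, so the repeller \eqref{eq-repeller} is as required.

\medskip\noindent(b) By (a), there are branches with $G(V)\subset\varphi(N_k)$ for each $k$. Insert them alternately into the sequence used for Theorem A(c). The conclusion follows from \eqref{eq-visits}, since each $x_k$ lies in the closure of $V$.

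\medskip\noindent(c) We use the separation argument of \cite{Jov24c}. By Theorem \ref{thm-inner}, there are $\zeta'\in\J(g)$, arbitrarily close to $\zeta$, and two points of $\Theta$ which separate $\zeta'$ from $p$ in $\partial\D$. The radii to these two points divide $\D$ into two sectors. Their images under $\varphi$, together with $\infty$, form a Jordan curve in $U\cup\{\infty\}$. The images of the two sectors lie on different sides of this curve, so their closures have no common point in $\partial U$.

Apply (a) to a crosscut neighbourhood of $\zeta'$ contained both in $N$ and in one sector. The other sector is a crosscut neighbourhood $N'$ of $p$. The resulting repeller is invariant under an iterate of $f$ and disjoint from $\overline{\varphi(N')}$. Hence none of its points is in the Carath\'eodory set. \hfill$\square$

\section{Basins and doubly parabolic Baker domains. Proof of Theorem B}

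It is enough to show that $\partial U\subset\Lambda(U)$. Indeed, $\partial U$ is dense in $\widehat\partial U$ by Lemma \ref{lem-access}, so this gives $\Lambda(U)=\widehat\partial U$. This set is not a single point, so $f|_U$ is not injective by Lemma \ref{lem-degree}, and Theorem A applies.

Suppose first that $U$ is an attracting basin. Let $S\subset U$ be a small circle about the fixed point. Any neighbourhood of $x\in\partial U$ contains a curve as in Lemma \ref{lem-access}. Its image under a high iterate starts inside $S$ and lands on $\J(f)$, so it meets $S$. Thus $x\in\Lambda(U)$.

The other two cases are treated together. A domain is {\em absorbing} for a map if it is forward invariant and every compact set is mapped into it by some iterate.

\begin{defi}{\bf (Doubly parabolic type)}\label{def-dp}
The map $f|_U$ is {\em doubly parabolic} if there are a simply connected absorbing domain $W\subset U$ and a holomorphic map $\Phi\colon U\to\C$ such that $\Phi\circ f=\Phi+1$, the map $\Phi$ is univalent on $W$, and $\Phi(W)$ is absorbing in $\C$ for $\zeta\mapsto\zeta+1$.
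\end{defi}

For simply connected Baker domains this is Cowen's definition; for the multiply connected case see \cite{Kon99,BFJK15}. Every parabolic basin satisfies it, with $W$ an attracting petal and $\Phi$ the Fatou coordinate. Note that, for each $R$, the closure of $D(n,R)$ lies in $\Phi(W)$ for all large $n$.

For the rest of the paper $f|_U$ is doubly parabolic, and we suppose that $x\in\partial U\sm\Lambda(U)$. Fix $z\in Z$. By Lemma \ref{lem-limit}, there is a disk $\Delta=D(x,2r)$ with
\begin{equation}\label{eq-miss}
\Delta\cap\Om(z)=\emptyset.
\end{equation}
We will show that a certain integral is both infinite and finite.

\subsection{A divergent integral}

\begin{lemma}{\bf (Local simple connectivity)}
Every component of $\Delta\cap U$ is simply connected.
\end{lemma}

\begin{proof}
Otherwise there is a Jordan curve $\gamma\subset\Delta\cap U$ whose interior $Y\subset\Delta$ meets $\J(f)$. Let $c\subset Y\cap U$ be a curve given by Lemma \ref{lem-access}. Take a closed spherical disk $\Delta'$ about the limit of the iterates in $U$, so small that it omits $z$ and some point of $\J(f)$. For large $n$, we have $f^n(\gamma)\subset W\cap\Delta'$.

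The connected sets $\Ch\sm\Delta'$ and $\Ch\sm W$ intersect, so they lie in the same component of $\Ch\sm f^n(\gamma)$. The complement $L$ of this component is a compact subset of $W\cap\Delta'$ which does not separate the sphere. Hence $U\sm L$ is a domain. It contains $z$ and a final part of $f^n(c)$. This part crosses a regular circle in $U\sm L$ which meets $Z$. So there is a regular path in $U\sm L$ from a point of $f^n(c)$ to $z$. Its lift of order $n$ starting on $c$ cannot meet $\gamma$, and therefore ends in $Y\cap\Om(z)$. This contradicts \eqref{eq-miss}.
\end{proof}

Let $V$ now be a component of $\Delta\cap U$ which meets $D(x,r)$. It has a boundary point in $D(x,r)$. Since $V$ is simply connected, this point is regular for the Dirichlet problem. So there is $y_0\in V$ such that Brownian motion started at $y_0$ leaves $V$ at a point of $D(x,r)$ with positive probability. Adding a constant to $\Phi$, we assume that $\Phi(y_0)=0$. Fix a smooth function $\chi\colon\C\to[0,1]$ with compact support in $\Delta$ and $\chi=1$ on $D(x,r)$. With $G_V$ denoting Green's function, put
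\[I\coloneqq\int_{V\cap\{|\Phi|<1\}}\chi(y)^2\,G_V(y_0,y)\,|\Phi'(y)|^2\,dA(y).\]

\begin{lemma}{\bf (Divergence)}\label{lem-infinite}
$I=\infty$.
\end{lemma}

\begin{proof}
We use standard properties of planar Brownian motion \cite{MP10}. Let $(b_t)$ start at $y_0$, and let $\tau$ be its exit time from $V$. Up to a positive constant, $I$ is the expectation of
\begin{equation}\label{eq-occupation}
\int_0^\tau\chi(b_t)^2\,\mathbf 1_{\{|\Phi(b_t)|<1\}}\,|\Phi'(b_t)|^2\,dt.
\end{equation}
Countable sets are polar, so the event $b_\tau\in D(x,r)\sm E_\infty$ has positive probability. On this event $b_\tau\in\partial U$, and $\chi(b_t)=1$ for $t$ near $\tau$.

We claim that, on this event, $\Phi(b_t)$ is unbounded for $t<\tau$. Suppose that $|\Phi(b_t)|<R$. Take $n$ so large that $f^n(y_0)\in W$ and $\overline{D(n,R)}\subset\Phi(W)$. The set of $t$ for which $f^n(b_t)=(\Phi|_W)^{-1}(\Phi(b_t)+n)$ contains $0$, and is open and closed in $[0,\tau)$. So $f^n(b_t)$ stays in a compact subset of $U$. This is impossible, because it tends to $f^n(b_\tau)\in\J(f)$.

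By conformal invariance, $\Phi(b_t)$ is a planar Brownian motion run with the clock $\int_0^t|\Phi'(b_s)|^2ds$. By the claim, this clock tends to infinity as $t\to\tau$ on our event. Planar Brownian motion almost surely spends infinite time in the unit disk. Hence \eqref{eq-occupation} is infinite with positive probability.
\end{proof}

\subsection{Counting sheets}

Let $\pi\colon\D\to U$ be a universal covering. Choose components $\widetilde V$ and $\widetilde W$ of $\pi^{-1}(V)$ and $\pi^{-1}(W)$; they are mapped conformally onto $V$ and $W$. Let $g\colon\D\to\D$ be the lift of $f$ with $g(\widetilde W)\subset\widetilde W$. Then $\widetilde W$ is absorbing for $g$, and $g$ has no fixed point. The inverse $\psi\colon\Phi(W)\to\widetilde W$ of $\Phi\circ\pi$ satisfies $g(\psi(\zeta))=\psi(\zeta+1)$. If $\tilde y_0\in\widetilde V$ lies over $y_0$, then $g^n(\tilde y_0)=\psi(n)$ for large $n$.

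The complement of $U$ contains a non-degenerate continuum, taken from $\partial V\cap\Delta$. So $\pi$ is of bounded type. At almost every point of $\partial\D$ it therefore has an angular limit outside the countable set $E_\infty$, and this limit is in $\partial U$. Since $\pi\circ g=f\circ\pi$, it follows that
\begin{equation}\label{eq-inner}
|g|\text{ has angular limit $1$ almost everywhere on }\partial\D.
\end{equation}

Call a path in $\D$ regular if its projection to $U$ is regular. Such a path can be lifted under every $g^k$ from every preimage. Let $u=\chi\circ\pi$ on $\widetilde V$, and $u=0$ elsewhere. This is a smooth function on $\D$ with finite Dirichlet integral. Define
\[v_k(w)\coloneqq\Big(\sum_{g^k(y)=w}u(y)^2\Big)^{1/2},\qquad\mu_k(w)\coloneqq\Big(\sum_{g^k(y)=w}\frac{|\nabla u(y)|^2}{|(g^k)'(y)|^2}\Big)^{1/2}.\]
By a change of variables, $\|\mu_k\|_{L^2(\D)}=\|\nabla u\|_{L^2(\D)}$ for all $k$. The lifts of a regular path $\gamma$ from $w$ to $w'$ match the preimages of $w$ with those of $w'$. So Minkowski's inequality gives
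\begin{equation}\label{eq-gradient}
v_k(w')\le v_k(w)+\int_\gamma\mu_k\,|dw|.
\end{equation}
Moreover,
\begin{equation}\label{eq-bounded}
\sup_kv_k(w)<\infty\quad\text{if $\pi(w)$ is joined to $z$ by a regular path $\beta$.}
\end{equation}
Indeed, $\chi$ is Lipschitz for the spherical metric, and it vanishes on $\Om(z)$ by \eqref{eq-miss}. As $\pi$ is injective on $\widetilde V$, the number $v_k(w)^2$ is at most a constant times the sum of $\ell^2$ over the lifts of $\beta$ of order $k$.

For large $n$, put
\[Q_n\coloneqq\psi(D(n,1)),\qquad\nu_n\coloneqq\int_{|\zeta|<1}v_n(\psi(n+\zeta))^2\,dA(\zeta),\]
and let $M_n$ be an automorphism of $\D$ sending $\psi(n)$ to $0$. The map $g$ sends $Q_n$ bijectively onto $Q_{n+1}$. The next lemma says that, when $\nu_{n+1}$ is large, all other preimages of $Q_{n+1}$ are far from $Q_n$. The reason is that a nearby second preimage would force $v_k$ to grow exponentially in $k$, contradicting \eqref{eq-bounded}.

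\begin{lemma}{\bf (Second preimages are far away)}\label{lem-second}
There are $n_0$ and $C$ with the following property. Let $n\ge n_0$, let $y\in\D\sm Q_n$ satisfy $g(y)\in Q_{n+1}$, and put $\eta=1-|M_n(y)|$. Then $\eta\le1/4$ and $\nu_{n+1}\le C\eta^{-1/2}$.
\end{lemma}

\begin{proof}
We use $M_n$ as a coordinate, so that $\psi(n)=0$, and rotate so that $y=1-\eta$. The functions $v_k$ and the metrics $\mu_k|dw|$ do not depend on the coordinate. The constants implied by $\lesssim$ and $\asymp$ are independent of $n$ and $y$.

\step{1}{The map $g$ near $\psi(n)$.}
Let $s=|\psi'(n)|$. The map $\psi$ is univalent, with values in $\D$, on disks about $n$ whose radii tend to infinity. Hence $s\to0$ as $n\to\infty$, and $|\psi'|\asymp s$ on $D(n,3)$ by Koebe's distortion theorem. So $Q_n$ and $Q_{n+1}$ lie within distance $O(s)$ of $0$, and have area $\asymp s^2$.

Pass for a moment to the upper half-plane, with the Denjoy--Wolff point at $\infty$ and $\psi(n)=i$. There $g(w)=w+h(w)$, with $\im h\ge0$ by Wolff's lemma, and $|h|\lesssim s$ on $Q_n$. By Carath\'eodory's inequality, $h\to0$ locally uniformly as $n\to\infty$. Returning to the disk, we choose $n_0$ so that, for $n\ge n_0$,
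\[Q_n\cup Q_{n+1}\subset D(0,\tfrac1{100}),\qquad g\text{ is injective and }|g(w)-w|<\tfrac1{100}\text{ on }D(0,\tfrac34).\]
There is $y'\in Q_n$ with $g(y')=g(y)$, and $y'\neq y$. Thus $\eta\le1/4$.

In the half-plane, $h(y)-h(y')=y'-y\ne0$. So $h$ is non-constant, and the Schwarz--Pick lemma for $h$ gives
\[\im y\,\im y'\le\im h(y)\,\im h(y').\]
Let $d$ be the hyperbolic distance between $y$ and $y'$. By Harnack's inequality, $\im h(y)\le e^d\im h(y')$ and $\im y\ge e^{-d}\im y'$. Therefore
\begin{equation}\label{eq-eta}
\eta\asymp e^{-d}\le\frac{\im h(y')}{\im y'}\lesssim s.
\end{equation}

\step{2}{A short set containing a point and two of its preimages.}
We work in the disk again. Let
\[\mu\coloneqq\sum_{j\ge0}2^{-j/2}\mu_{n+1+j},\qquad\text{so that }\ \|\mu\|_{L^2(\D)}\lesssim1.\]
For $|\alpha|<1/100$, consider the segment
\[L_\alpha\coloneqq\D\cap\{1+\eta-te^{i\alpha}:0\le t\le1+\eta\}.\]
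It runs from $\partial\D$, which it meets non-tangentially, to a point of $D(0,1/50)$, and $\eta\le t\le2$ along it. In polar coordinates about $1+\eta$, the Cauchy--Schwarz inequality gives
\[\int\!\!\int_{L_\alpha}\mu\,dt\,d\alpha\le\|\mu\|_{L^2(\D)}\Big(\int\!\!\int_\eta^2\frac{dt}{t}\,d\alpha\Big)^{1/2}\lesssim\sqrt{\log(2/\eta)}.\]
By Lemma \ref{lem-regular} and \eqref{eq-inner}, we can fix $\alpha$ such that $\int_{L_\alpha}\mu\,|dw|\lesssim\sqrt{\log(2/\eta)}$, all compact arcs of $L_\alpha$ are regular, and $|g|\to1$ along $L_\alpha$ towards $\partial\D$.

Next, let $S$ be a circle about $0$ with radius in $(1/4,1/2)$, and let $S'$ be its preimage under $g$ in $D(0,3/4)$. Averaging over the radius, we choose $S$ so that both curves are regular, $\pi(S)$ meets $Z$, and $\int_{S\cup S'}\mu\,|dw|\lesssim1$. Both curves surround $D(0,1/5)$, so $L_\alpha$ meets both. Thus any two points of $\Gamma\coloneqq L_\alpha\cup S\cup S'$ are joined by a simple regular path in $\Gamma$, and
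\[\int_\Gamma\mu\,|dw|\lesssim\sqrt{\log(2/\eta)}.\]

The point of $L_\alpha$ with $t=2\eta$ is within $\eta/50$ of $y$, so its pseudo-hyperbolic distance from $y$ is at most $1/50$. Hence $|g|<1/4$ at this point. The part of $L_\alpha$ with $t\le2\eta$ lies outside $D(0,3/4)$, and $|g|\to1$ at its other end. So it contains a point $a$ with $w_0\coloneqq g(a)\in S$. There is also $a'\in S'$ with $g(a')=w_0$, and $a'\ne a$.

\step{3}{The doubling inequality.}
By the definition of $v_k$ and \eqref{eq-gradient}, for every $k$,
\[v_{k+1}(w_0)\ge\big(v_k(a)^2+v_k(a')^2\big)^{1/2}\ge\sqrt2\,\Big(v_k(w_0)-\int_\Gamma\mu_k\,|dw|\Big).\]
The sequence $v_k(w_0)$ is bounded, by \eqref{eq-bounded}. Iterating the inequality from $k=n+1$ on, we get $v_{n+1}(w_0)\le\int_\Gamma\mu\,|dw|$. Since $\mu_{n+1}\le\mu$, it follows that $v_{n+1}\lesssim\sqrt{\log(2/\eta)}$ on all of $S$.

\step{4}{Averaging over $Q_{n+1}$.}
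By Lemma \ref{lem-regular}(a) and Fubini's theorem, for almost every $q\in Q_{n+1}$, almost every segment from $q$ to $S$ is regular. Averaging \eqref{eq-gradient} over the directions gives
\[v_{n+1}(q)\lesssim\sqrt{\log(2/\eta)}+T(q),\qquad T(q)\coloneqq\int_\D\frac{\mu(w)}{|w-q|}\,dA(w).\]
The kernel $1/|w|$ is locally in $L^{8/5}$, so $\|T\|_{L^8(\D)}\lesssim1$ by Young's inequality. By H\"older's inequality, the mean of $T^2$ over $Q_{n+1}$ is $\lesssim(s^2)^{-1/4}$. As $|\psi'|\asymp s$ on $D(n+1,1)$, the number $\nu_{n+1}$ is comparable to the mean of $v_{n+1}^2$ over $Q_{n+1}$. Using \eqref{eq-eta}, we conclude that
\[\nu_{n+1}\lesssim\log(2/\eta)+s^{-1/2}\lesssim\eta^{-1/2}.\qedhere\]
\end{proof}

\subsection{End of the proof}

Increase $n_0$ so that $g^{n}(\tilde y_0)=\psi(n)$ for $n\geq n_0$. For $|\zeta|<1$, the fibre of $\Phi\circ\pi$ over $\zeta$ is the increasing union of the sets
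\[A_n(\zeta)\coloneqq g^{-n}(\psi(n+\zeta)),\qquad n\ge n_0.\]
Also $\nu_n=\int_{|\zeta|<1}\sum_{y\in A_n(\zeta)}u(y)^2\,dA(\zeta)$, so $(\nu_n)$ is non-decreasing. For $y\in\widetilde V$ we have $G_V(y_0,\pi(y))\le G_\D(\tilde y_0,y)$. A change of variables therefore gives
\[I\le\int_{|\zeta|<1}\ \sum_{y\in\bigcup_nA_n(\zeta)}u(y)^2\,G_\D(\tilde y_0,y)\,dA(\zeta).\]

By Littlewood's inequality, the terms with $y\in A_{n_0}(\zeta)$ add up to at most $G_\D(\psi(n_0),\psi(n_0+\zeta))$, which is an integrable function of $\zeta$.

Now let $y\in A_{n+1}(\zeta)\sm A_n(\zeta)$. Then $g^n(y)\notin Q_n$ and $g^{n+1}(y)\in Q_{n+1}$, so Lemma \ref{lem-second} applies to $g^n(y)$. In particular $\nu_{n+1}<\infty$. By the Schwarz--Pick lemma,
\[G_\D(\tilde y_0,y)\le G_\D(\psi(n),g^n(y))=-\log(1-\eta)\le2\eta\le\kappa(\nu_{n+1}),\qquad\kappa(t)\coloneqq\min\{1,2C^2t^{-2}\}.\]
So, for each $n$ for which such points exist, they contribute at most $(\nu_{n+1}-\nu_n)\,\kappa(\nu_{n+1})$ to the integral. Since $\kappa$ is non-increasing, these contributions add up to at most $\int_0^\infty\kappa(t)\,dt<\infty$.

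Hence $I<\infty$, contradicting Lemma \ref{lem-infinite}. Therefore $\partial U\subset\Lambda(U)$, and Theorem B follows. \hfill$\square$

\end{document}
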